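\documentclass{llncs}
\usepackage{times}
\usepackage{amssymb,amsmath}

\title{Searching for the corners of a shortest path\\ in an arrangement of lines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
Take $n$ lines in the plane and two points on them. The fastest known exact method to find a shortest path between the points that stays on the lines constructs all crossings of the lines, and takes $\Theta(n^2)$ time. We give an $O(n\log n)$-time $O(n)$-space technique that selects $O(n)$ crossings, at which some shortest path makes all of its turns. From it we obtain:
(1) an exact algorithm for the shortest path in an arrangement of lines that runs in optimal $O(n\log n)$ time;
(2) shortest path queries inside a crossing of two bundles of edges in the overlap of two plane graphs, in time near-linear in the number of edges involved.
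The first result answers the question, open since the 1990s, of whether subquadratic time is possible.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $L$ be a set of $n$ lines, regarded as roads, and let $s$ and $t$ be two points on them. A Euclidean shortest route from $s$ to $t$ along the roads can be found in $O(n^2)$ time: construct the arrangement of $L$, and run the linear-time shortest path algorithm for planar graphs~\cite{hkrs97}. The route has at most $n$ edges, so nearly all of the constructed crossings go unused. Whether $o(n^2)$ time suffices is a question attributed to van Kreveld, and recorded by Erickson~\cite{erickson} and Mitchell~\cite{m00}.

Faster algorithms are known only for approximate answers or for special arrangements. Bose et al.~\cite{bekms96} find a path of at most twice the optimal length in $O(n\log n)$ time, and Hart~\cite{h02} and Likhtarov~\cite{l20} give finer approximations. Likhtarov also identifies lines that a shortest path never uses. Eppstein and Hart~\cite{eh99} solve the problem exactly in $O(n+k^2)$ time if the lines have $k$ orientations, and Kavitha and Varadarajan~\cite{kv03} solve it in linear time for a grid formed by two pencils. To our knowledge, no subquadratic exact algorithm was known in general.

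Our technique resembles the approach of Iacono, Khramtcova, and Langerman~\cite{ikl17} to the overlap of two plane graphs. They leave the quadratically many crossings implicit, and extract from each edge only a few \emph{interesting} ones. In their Voronoi diagram applications, the extraction is guided by a one-parameter family of disks, in which each site is compatible with an interval of parameters. We show that the corners of a shortest path obey a test of the same kind, with the disks tangent to the two lines at the corner. For lines, all crossings that pass the test can be read off one convex hull. We use the data structure of~\cite{ikl17} in Section~\ref{sec:bundles}.

\subsection{Our result}

We work in the real RAM with square roots, as the quadratic algorithm does, and we consider the problem below.

\begin{problem}[Corner selection]\label{prob:corner}
Given $L$, $s$ and $t$, construct a graph with $O(n)$ vertices and edges, whose edges are segments of lines of $L$, and which contains a shortest path from $s$ to $t$ in the arrangement of $L$.
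\end{problem}

We solve Problem~\ref{prob:corner} in $O(n\log n)$ time and $O(n)$ space (see Section~\ref{sec:technique}). The solution holds for all inputs, including those with parallel or concurrent lines (see Section~\ref{sec:degenerate}). It has the following consequences.

\begin{enumerate}
\item A shortest path between two points in an arrangement of $n$ lines can be computed in deterministic $O(n\log n)$ time and $O(n)$ space, and this time is optimal (see Section~\ref{sec:path}). The previous bound was $O(n^2)$. Our exact algorithm is as fast as the $2$-approximation of~\cite{bekms96}.

\item Two plane graphs of total complexity $n$ can be preprocessed in $O(n\log n)$ time so that a shortest path inside a crossing of two bundles, with $k$ edges in total, is found in $O(\log n+k\log k)$ time (see Section~\ref{sec:bundles}). Searching the crossing explicitly may take $\Theta(k^2)$ time.
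\end{enumerate}

Some of our ingredients are old. Lemma~\ref{lem:connected}, and the restriction to a convex region that it gives, are standard for this problem (see~\cite{bekms96,eh99}). The equality case behind Lemma~\ref{lem:flip} is the classical fact that a quadrilateral with an excircle has equal sums of adjacent sides, which underlies Urquhart's theorem~\cite{p76}. Tangent lengths, and the representation of oriented lines by points on a cylinder, belong to Laguerre geometry~\cite{pp98}. The new step is Proposition~\ref{prop:corner}.

\section{The technique to select the corners}\label{sec:technique}

We assume that the lines are distinct and not all parallel, and that none contains both $s$ and $t$; otherwise the problem is trivial. A \emph{path} is a polygonal curve contained in the union of the lines. Its \emph{edges} are its maximal straight pieces, and its \emph{corners} are the common endpoints of consecutive edges.

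The technique has three steps. We first confine the shortest path to a convex region, and define the interesting crossings (see Section~\ref{sec:lines}). We then prove that every corner in the interior of that region is interesting (see Section~\ref{sec:disks}). Last, we connect the selected points into a graph (see Section~\ref{sec:graph}).

\subsection{Bounding and separating lines}\label{sec:lines}

A line of $L$ is \emph{separating} if $s$ and $t$ lie in different open halfplanes bounded by it. Otherwise it is \emph{bounding}. In particular, the lines through $s$ or $t$ are bounding. Each bounding line has exactly one closed halfplane that contains both $s$ and $t$. Let $K$ be the intersection of these halfplanes; it may be unbounded.

The points $s$ and $t$ lie on $\partial K$, and the open segment $st$ lies in the interior of $K$. Thus a separating line passes through the interior of $K$ and meets $\partial K$ at most twice, while a bounding line avoids the interior of $K$.

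\begin{lemma}\label{lem:connected}
Let $P$ be a shortest path from $s$ to $t$.
(i) If $P$ meets a line of $L$, then it does so in a single point or in a single segment.
(ii) $P$ is contained in $K$.
(iii) For a separating line $\ell$, the part of $P$ before it meets $\ell$ lies strictly on the side of $s$, and the part after it leaves $\ell$ lies strictly on the side of $t$.
\end{lemma}

\begin{proof}
If $P$ meets a line of $L$ in two points, then the subpath between them is the straight segment, since otherwise that segment would be a shortcut. This proves (i), and (iii) follows. If $P$ left the closed halfplane of a bounding line, it would have to return to that line, contradicting (i). This proves (ii). \qed
\end{proof}

There are only $O(n)$ possible corners on $\partial K$. The difficulty lies in the \emph{inner} corners, that is, those in the interior of $K$. Every line through an inner corner is separating.

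Write a separating line $\ell$ as $\{w : \nu_\ell\cdot w=h_\ell\}$, where $\nu_\ell$ is the unit normal pointing to the side of $t$. Its \emph{lift} is the point
\[
\ell^*=(\nu_\ell,h_\ell)\in\mathbb{R}^3 .
\]
A change of Euclidean coordinates in the plane acts on the lifts by an invertible linear map, so it does not affect the next definition.

\begin{definition}
The crossing of two separating lines is \emph{interesting} if their lifts are joined by an edge of the convex hull of the lifts of all separating lines. If there are fewer than four separating lines, all their crossings are interesting.
\end{definition}

By Euler's formula, there are at most $3n$ interesting crossings. Until Section~\ref{sec:degenerate} we assume general position:
\begin{itemize}
\item[] (G1) no separating line is parallel to another line of $L$;
\item[] (G2) no three separating lines have a common point;
\item[] (G3) no four lifts are coplanar.
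\end{itemize}

\subsection{The disks at an inner corner}\label{sec:disks}

Fix a shortest path $P$ and an inner corner $X$ of it. Let $P$ enter $X$ along the line $b$ in the unit direction $e_b$, and leave $X$ along the line $r$ in the unit direction $e_r$. We choose coordinates, reflecting the plane if necessary, so that
\[
X=(0,0),\qquad e_r=(1,0),\qquad e_b=(\cos\gamma,-\sin\gamma),\qquad 0<\gamma<\pi .
\]
Let $W$ be the closed wedge spanned by $e_r$ and $e_b$. By Lemma~\ref{lem:connected}, $e_r$ points to the side of $b$ that contains $t$, and $e_b$ points to the side of $r$ that contains $t$. By the same lemma, the part of $P$ after $X$ lies in $W$, and the part before $X$ lies in $-W$. Put
\[
\rho=\tan\frac{\gamma}{2},\qquad m=\frac{e_r+e_b}{1+\cos\gamma}=(1,-\rho).
\]
Since $\nu_r=(0,-1)$ and $\nu_b=(\sin\gamma,\cos\gamma)$, we have
\begin{equation}\label{eq:m}
\nu_r\cdot m=\nu_b\cdot m=\rho,\qquad e_r\cdot m=e_b\cdot m=1 .
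\end{equation}

A line of $L$ other than $r$ and $b$ is \emph{early} if $P$ meets it before $X$, and \emph{late} if $P$ meets it after $X$. Bounding lines that $P$ touches are included. No early or late line passes through $X$, by (G2). No line is both early and late, by Lemma~\ref{lem:connected}(i). Every separating line other than $r$ and $b$ is early or late. Both kinds exist, because $s$ and $t$ lie on bounding lines.

Write an early or late line $\ell$ as $\{w:\nu_\ell\cdot w=h_\ell\}$ with $|\nu_\ell|=1$, taking $h_\ell<0$ if $\ell$ is early and $h_\ell>0$ if $\ell$ is late. For separating lines this agrees with the earlier notation, by Lemma~\ref{lem:connected}(iii). The \emph{threshold} of $\ell$ is
\[
u(\ell)=\frac{\nu_\ell\cdot m-\rho}{h_\ell}.
\]
The only unit vectors $\nu$ with $\nu\cdot m=\rho$ are $\nu_r$ and $\nu_b$. Hence no threshold is zero, by (G1).

For $u\neq 0$, let $D(u)$ be the closed disk with center $m/u$ and radius $\rho/|u|$. By~\eqref{eq:m}, it touches $r$ at $e_r/u$ and touches $b$ at $e_b/u$. It lies in $W$ if $u>0$, and in $-W$ if $u<0$. The signed distance from $\ell$ to its center is
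\begin{equation}\label{eq:dist}
\nu_\ell\cdot \frac{m}{u}-h_\ell=\frac{\rho+h_\ell\,\bigl(u(\ell)-u\bigr)}{u}.
\end{equation}
So a late line with $u(\ell)\ge u$ avoids the interior of $D(u)$, and it is tangent to $D(u)$ exactly when $u(\ell)=u$.

We will prove that no early threshold exceeds a late one. The first lemma turns a disk into a lower bound on the length of a path.

\begin{lemma}\label{lem:tangent}
Let $D$ be a disk. For a point $w$ not interior to $D$, let $T(w)$ be the length of a tangent segment from $w$ to $D$. If a line $\ell$ avoids the interior of $D$, then $|T(w)-T(w')|\le|ww'|$ for distinct points $w,w'\in\ell$. The inequality is strict unless $\ell$ is tangent to $D$. If $\ell$ touches $D$ at $z$, then $T(w)=|wz|$ for all $w\in\ell$.
\end{lemma}

\begin{proof}
Let $D$ have radius $R$, and let its center be at distance $\delta\ge R$ from $\ell$. Parametrize $\ell$ by the signed distance $x$ from its point nearest to the center. Then $T=\sqrt{x^2+\delta^2-R^2}$. This equals $|x|$ if $\delta=R$. If $\delta>R$, its derivative has absolute value less than $1$ everywhere. \qed
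\end{proof}

\begin{lemma}\label{lem:extreme}
Some late line of minimum threshold meets the edge of $P$ that leaves $X$. Some early line of maximum threshold meets the edge of $P$ that enters $X$.
\end{lemma}

\begin{proof}
Let $\ell_0$ be a late line of minimum threshold $u$, and let $Y$ be a point of $P$ on $\ell_0$. Then $Y\in W$. If $Y$ lies on the edge leaving $X$, the first claim holds. Otherwise, let $\ell'$ be the line containing the next edge of $P$. This line is late, and it passes through the endpoint of the edge leaving $X$. It suffices to show that $u(\ell')=u$.

Let $T$ be the tangent length to $D(u)$, and let $z$ be the point where $\ell_0$ touches $D(u)$. We claim that the arrangement contains a path from $X$ to $Y$ of length exactly $|T(Y)-T(X)|$. It runs along $r$ or $b$ to a point $Y'\in\ell_0$, and then along $\ell_0$.

Suppose first that $u<0$. Then $z\notin W$. Let $Y'$ be the point at which the segment from $z$ to $Y$ enters $W$. Along $XY'$ we move away from the point of tangency $e_r/u$ or $e_b/u$, and along $Y'Y$ we move away from $z$. By Lemma~\ref{lem:tangent}, $T$ increases at unit rate on both segments.

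Suppose now that $u>0$. By~\eqref{eq:dist}, $D(u)$ and $X$ lie on opposite sides of $\ell_0$. Hence $\ell_0$ meets both the segment from $X$ to $e_r/u$ and the segment from $X$ to $e_b/u$. These two intersection points are the endpoints of $\ell_0\cap W$, which contains $Y$ and $z$. Let $Y'$ be an endpoint such that $Y$ lies on the segment $Y'z$. Along each of $XY'$ and $Y'Y$ we approach the point of tangency of the current line, without passing it. So $T$ decreases at unit rate on both segments, and the claim follows.

Every edge of $P$ between $X$ and $Y$ lies on $r$ or on a late line. By the choice of $u$, all these lines avoid the interior of $D(u)$. By Lemma~\ref{lem:tangent}, the subpath of $P$ from $X$ to $Y$ has length at least $|T(Y)-T(X)|$. It contains a piece of $\ell'$ of positive length, so the inequality is strict unless $\ell'$ is tangent to $D(u)$. As $P$ is shortest, $\ell'$ is tangent, that is, $u(\ell')=u$.

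For the second statement, reverse $P$ and apply the map $w\mapsto -w$. This exchanges the roles of $r$ and $b$, keeps $m$ and $\rho$, exchanges early and late lines, and negates all thresholds. \qed
\end{proof}

\begin{lemma}\label{lem:flip}
If an early line $\ell_1$ meets the edge of $P$ that enters $X$, and a late line $\ell_2$ meets the edge that leaves $X$, then $u(\ell_1)\le u(\ell_2)$.
\end{lemma}

\begin{proof}
Let $Y_1=-\beta e_b$ and $Y_2=\alpha e_r$, with $\alpha,\beta>0$, be the two meeting points. Let $A$ and $B$ be the angles of the triangle $Y_1XY_2$ at $Y_1$ and at $Y_2$. Then $A+B=\gamma$, and $\alpha/\beta=\sin A/\sin B$.

Take the ray of $\ell_2$ from $Y_2$ that lies on the same side of $r$ as $Y_1$, and let $\varphi\in(0,\pi)$ be its angle with the segment $Y_2X$. Likewise, take the ray of $\ell_1$ from $Y_1$ that lies on the same side of $b$ as $Y_2$, and let $\psi\in(0,\pi)$ be its angle with $Y_1X$. Since $\ell_2$ is not early, it misses the segment $Y_1X$, so $\varphi>B$. In the same way $\psi>A$. Thus both rays lie on the side of the line $Y_1Y_2$ opposite to $X$. They form angles $\psi-A$ and $\varphi-B$ with the segment $Y_1Y_2$.

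We have $\nu_{\ell_2}=(\sin\varphi,\cos\varphi)$ and $h_{\ell_2}=\alpha\sin\varphi$. This gives the first formula below, and the symmetry used in Lemma~\ref{lem:extreme} gives the second:
\[
u(\ell_2)=\frac{1-\rho\cot(\varphi/2)}{\alpha},\qquad
u(\ell_1)=-\frac{1-\rho\cot(\psi/2)}{\beta}.
\]
Assume that $u(\ell_2)<u(\ell_1)$. Multiplying by $\alpha\beta$ and using $\alpha/\beta=\sin A/\sin B$, we obtain
\begin{equation}\label{eq:flip}
\frac{\sin A+\sin B}{\rho}<\sin A\,\cot\frac{\psi}{2}+\sin B\,\cot\frac{\varphi}{2}.
\end{equation}
The left side equals $\cos A+\cos B$, because $\rho=\tan\frac{A+B}{2}$. Define the positive numbers
\[
p=\tan\frac A2,\qquad q=\tan\frac B2,\qquad x=\tan\frac{\psi-A}{2},\qquad y=\tan\frac{\varphi-B}{2}.
\]
From $\cot(\psi/2)=(1-px)/(p+x)$ and $\sin A=2p/(1+p^2)$ we get
\[
\sin A\,\cot\frac{\psi}{2}=\frac{2p}{p+x}-1+\cos A ,
\]
and the same identity holds with $B,\varphi,q,y$ in place of $A,\psi,p,x$. So~\eqref{eq:flip} becomes $\frac{p}{p+x}+\frac{q}{q+y}>1$, which is equivalent to $xy<pq$.

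Since $A+B<\pi$, we have $pq<1$. Hence $xy<1$, so $(\psi-A)+(\varphi-B)<\pi$, and the two rays meet in a point $Z$. In a triangle with base $d$ and base angles $\theta$ and $\theta'$, the other two sides have total length
\[
d\,\frac{\sin\theta+\sin\theta'}{\sin(\theta+\theta')}
=d\,\frac{1+\tan(\theta/2)\tan(\theta'/2)}{1-\tan(\theta/2)\tan(\theta'/2)} .
\]
With $d=|Y_1Y_2|$, this yields
\[
|Y_1Z|+|ZY_2|=d\,\frac{1+xy}{1-xy}<d\,\frac{1+pq}{1-pq}=|Y_1X|+|XY_2| .
\]
Thus $P$ can be shortened along $\ell_1$ and $\ell_2$, a contradiction. \qed
\end{proof}

We can now combine the two lemmas.

\begin{proposition}\label{prop:corner}
Under (G1)--(G3), every inner corner of a shortest path from $s$ to $t$ is an interesting crossing.
\end{proposition}

\begin{proof}
We keep the notation above, and we may assume that there are at least four separating lines. By Lemmas~\ref{lem:extreme} and~\ref{lem:flip}, the maximum early threshold is at most the minimum late threshold. Let $u$ be the latter. Consider the non-constant affine function
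\[
g(\nu,h)=\nu\cdot m-\rho-uh
\]
on $\mathbb{R}^3$. By~\eqref{eq:m}, and since $h_r=h_b=0$, it vanishes at $r^*$ and $b^*$.

For any other separating line $\ell$ we have $g(\ell^*)=h_\ell\,(u(\ell)-u)$. If $\ell$ is late, then $h_\ell>0$ and $u(\ell)\ge u$. If $\ell$ is early, then $h_\ell<0$ and $u(\ell)\le u$. In both cases $g(\ell^*)\ge0$.

Hence $g=0$ is a supporting plane of the convex hull of the lifts, and it contains $r^*$ and $b^*$. By (G3) it contains at most three lifts, and no three lifts are collinear. So $r^*b^*$ is an edge of the hull. \qed
\end{proof}

In planar terms, the disk $D(u)$ in this proof touches $r$ and $b$, and lies in the cell of $s$ or in the cell of $t$ in the arrangement of the separating lines. The path can therefore turn only between lines that are Voronoi neighbors in one of these two cells, although the turn itself may be far from both.

\subsection{The resulting graph}\label{sec:graph}

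We compute $K$ and the convex hull of the lifts, each in $O(n\log n)$ time and $O(n)$ space~\cite{ps85}. For each separating line we find its intersections with $\partial K$ by binary search. Then we mark points as follows.
\begin{itemize}
\item On each separating line, we mark its intersections with $\partial K$ and its interesting crossings.
\item On $\partial K$, we mark $s$, $t$, the vertices of $K$, and the intersections with the separating lines.
\end{itemize}
We sort the marks along each separating line and along $\partial K$, and join consecutive marks by an edge. Marks at the same point are identified. Let $H$ be the resulting graph, with Euclidean edge lengths. Its edges may cross at points that are not vertices.

\begin{theorem}\label{thm:select}
Problem~\ref{prob:corner} can be solved in $O(n\log n)$ time and $O(n)$ space.
\end{theorem}

\begin{proof}
We assume (G1)--(G3) here; Section~\ref{sec:degenerate} removes them. There are $O(n)$ marks, so $H$ has size $O(n)$ and is built within the stated bounds. Each of its edges is a segment of a line of $L$.

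Consider an edge of a shortest path $P$. Suppose that it lies on a separating line. Such a line contains neither $s$ nor $t$, so both endpoints of the edge are corners. Each of them is on $\partial K$ or is inner. By Proposition~\ref{prop:corner}, both are marked on that line.

Suppose instead that the edge lies on a bounding line. As $P\subset K$, it lies on $\partial K$. Each of its endpoints is $s$, or $t$, or a point of $K$ on a second line. If the second line is bounding, the point is a vertex of $K$. Otherwise it is an intersection of a separating line with $\partial K$. So both endpoints are marked on $\partial K$.

In either case the edge is a union of edges of $H$. Hence $H$ contains $P$. \qed
\end{proof}

\section{Applications}\label{sec:appl}

We now derive the two results announced in Section~\ref{sec:intro}.

\subsection{The shortest path in an arrangement of lines}\label{sec:path}

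Every path in $H$ is a path in the arrangement, and $H$ contains a shortest one. So it suffices to run Dijkstra's algorithm on $H$, which takes $O(n\log n)$ time.

The matching lower bound comes from sorting. Given distinct reals $x_1,\dots,x_n$, take the tangents to the parabola $y=x^2$ at these abscissae. Let $s$ and $t$ be the leftmost and the rightmost points of tangency. No line is separating, so by Lemma~\ref{lem:connected} the shortest path follows $\partial K$. This is an unbounded convex chain with one edge on each line, in the order of the $x_i$. Reporting the path thus sorts the numbers, which requires $\Omega(n\log n)$ steps in the algebraic computation tree model~\cite{bo83}. Together with Theorem~\ref{thm:select}, this gives the following.

\begin{theorem}\label{thm:path}
Given $n$ lines in the plane and two points on them, a shortest path between the points along the lines can be computed in $O(n\log n)$ time and $O(n)$ space. The time bound is optimal for reporting the path in the algebraic computation tree model.
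\end{theorem}

\subsection{Crossing bundles in the overlap of two plane graphs}\label{sec:bundles}

Let $\mathcal{R}$ (red) and $\mathcal{B}$ (blue) be plane straight-line graphs with $n$ vertices and edges in total. Assume that their vertices have distinct $x$-coordinates, and that no two edges share a segment. Iacono et al.~\cite{ikl17} preprocess such a pair in $O(n\log n)$ time and $O(n)$ space. Afterwards, for each red edge, a balanced search tree on its crossings with the blue edges can be navigated in $O(1)$ time per step.

A \emph{bundle crossing} is a closed convex quadrilateral $Q$ that contains no vertex of either graph, and whose sides lie alternately on red and on blue edges. If $k$ edges meet $Q$, they may cross $\Theta(k^2)$ times in it.

\begin{theorem}
The graphs $\mathcal{R}$ and $\mathcal{B}$ can be preprocessed in $O(n\log n)$ time and $O(n)$ space for the following queries. Given the four edges that bound a bundle crossing $Q$, and two points of $Q$ on edges of the graphs, a shortest path between the points along the edges and within $Q$ is found in $O(\log n+k\log k)$ time, where $k$ is the number of edges that meet $Q$.
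\end{theorem}

\begin{proof}
We build the structure of~\cite{ikl17} twice, the second time with the colors exchanged. Apart from the four given edges, a blue edge that meets $Q$ crosses both red sides, and a red edge that meets $Q$ crosses both blue sides. So we can list all $k$ edges in $O(\log n+k)$ time, by one range search along a red side and one along a blue side.

Each listed edge meets $Q$ in the same set as its supporting line. We apply Theorem~\ref{thm:path} to these $k$ lines. The lines through the sides of $Q$ do not separate the query points, so by Lemma~\ref{lem:connected} the resulting path stays in $Q$. \qed
\end{proof}

\section{Corner selection for degenerate arrangements}\label{sec:degenerate}

It remains to prove Theorem~\ref{thm:select} without (G1)--(G3). We perturb the separating lines symbolically~\cite{em90,y90}, and we use the perturbation only to decide which crossings to mark. The bounding lines stay fixed.

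Place $s$ and $t$ on the $x$-axis, with $s$ on the left. A separating line is then described by two parameters $z\in(-1,1)$ and $h$, its normal being $(1-z^2,\,2z)/(1+z^2)$. Each violation of (G1)--(G3) is the vanishing of a nonzero polynomial of bounded degree in these parameters. Let $C$ be an integer constant larger than all these degrees. Number the parameters of all separating lines, and add $\varepsilon^{C^j}$ to the $j$-th one.

Distinct monomials in the Taylor expansion of any of these polynomials give distinct powers of $\varepsilon$. So for all sufficiently small $\varepsilon>0$ the polynomial is nonzero, and its sign is that of its lowest-order nonvanishing term, which is found in $O(1)$ time. This applies in particular to the orientation test for four lifts. We can therefore compute, in $O(n\log n)$ time, the set $E$ of the $O(n)$ pairs of lines whose crossings are interesting for all small $\varepsilon$.

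We build $H$ on the unperturbed lines as in Section~\ref{sec:graph}, taking as interesting the crossings of the non-parallel pairs in $E$.

\begin{lemma}
The graph $H$ contains a shortest path from $s$ to $t$.
\end{lemma}

\begin{proof}
For small $\varepsilon$ the perturbed lines still separate $s$ from $t$, so $K$ does not change. Let $d$ be the length of a shortest path in the original arrangement. Consecutive lines of that path are not parallel, and its first and last lines are bounding. Hence the same sequence of lines gives a path of length $d+o(1)$ in the perturbed arrangement.

Let $P_\varepsilon$ be a shortest path in the perturbed arrangement. Its length is at most $d+o(1)$, so it stays in a bounded region. It uses each line at most once, by Lemma~\ref{lem:connected}. Each of its corners is on $\partial K$ or is the crossing of a pair in $E$, by Proposition~\ref{prop:corner}. We can thus choose a sequence $\varepsilon\to0$ along which all $P_\varepsilon$ follow the same sequence of lines, each corner stays in the same one of these two cases, and the corners converge.

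The limit is a walk from $s$ to $t$ on the original lines, contained in $K$ and of length at most $d$. Some of its edges may have length zero. Each of its corners lies on two distinct lines, which are therefore not parallel, and is on $\partial K$ or is the crossing of a pair in $E$. The case analysis in the proof of Theorem~\ref{thm:select} now shows that every edge of this walk is a union of edges of $H$. So $H$ contains a path from $s$ to $t$ of length at most $d$. \qed
\end{proof}

This completes the proofs of Theorems~\ref{thm:select} and~\ref{thm:path} for arbitrary arrangements.

\end{document}
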